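\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newtheorem{thm}{Theorem}
\newtheorem{defi}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\title{Every real polynomial eigenvalue problem is close to a well conditioned one, uniformly in the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}
{\bf Abstract.} We prove that every real matrix polynomial of degree $d$ with coefficients of norm at most one is within $\delta$ of a real matrix polynomial whose eigenvalues and eigenvector basis have condition number at most $(d/\delta)^C$, whatever the size of the matrices. This settles the real form of a question of Davidson, Herrero and Salinas. We also obtain a dimension-free bound for Hermitian matrix polynomials under Hermitian perturbations. For the real eigenvalues of real, or real symmetric, matrix polynomials we obtain the bound $2/\delta$, which has the optimal order.
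\end{quote}

\section*{Introduction}

The condition number of a numerical problem measures how fast the output moves when the input is perturbed \cite{BCSS}. It is usually infinite at some inputs, and there are two ways of saying that such inputs are exceptional:
\begin{enumerate}
\item A random input is well conditioned.
\item Every input is close to a well conditioned one.
\end{enumerate}
The second statement is the one that applies to a given input, since a backward stable algorithm may replace its input by a nearby one. It is normally deduced from a version of the first, by adding noise. In this paper we prove it for the real polynomial eigenvalue problem (PEVP) with a bound that does not depend on the size of the matrices. Random inputs satisfy no such bound.

An input of the PEVP is a tuple $A=(A_0,\dots,A_d)$ of $n\times n$ matrices, $d\ge1$. We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_F$ for the Frobenius norm, and $\|A\|=\max_j\|A_j\|$. The eigenvalues of $A$ are the points $[\alpha:\beta]$ of the projective line at which $\sum_j\alpha^j\beta^{d-j}A_j$ is singular. In the chart $z=\alpha/\beta$ this matrix becomes $P_A(z)=\sum_j z^jA_j$. A simple eigenvalue $\lambda$ with right and left eigenvectors $r,\ell$ has the absolute condition number \cite{DT}
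\begin{equation}\label{eq:mu}
\mu_0(A,\lambda)=\frac{\|(1,\lambda,\dots,\lambda^d)\|}{1+|\lambda|^2}\,\frac{\|r\|\,\|\ell\|}{|\ell^*P_A'(\lambda)r|},
\end{equation}
with the corresponding formula in the other chart if $\lambda=\infty$. The relative condition number is $\|A\|_F\,\mu_0(A,\lambda)$.

Beltr\'an and Kozhasov \cite{BK} proved the first statement above. They computed the expected sum of the relative condition numbers of the real eigenvalues, for real Gaussian and for real symmetric Gaussian coefficients. If a real Gaussian input is scaled so that $\|A\|\approx1$, their formula says that the numbers $\mu_0(A,\lambda)$ add up to about $\pi n$ on the average. For fixed $d$ this sum has about $\sqrt n$ terms \cite{EK}.

We shall control a stronger quantity, which takes into account all the eigenvalues and the eigenvectors. For a square matrix $M$ let
\[
\kappa_V(M)=\inf\{\|S\|\,\|S^{-1}\|: S^{-1}MS\text{ is normal}\},
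\]
with $\kappa_V(M)=\infty$ if $M$ is not diagonalizable. If $A_d$ is invertible, the block companion matrix $C_A$ has first block row $-A_d^{-1}(A_{d-1},\dots,A_0)$, identity blocks just below the diagonal, and zeros elsewhere.

\begin{defi}[Condition number of the complete PEVP]
We set $\kappa(A)=\|A_d^{-1}\|\,\kappa_V(C_A)$, and $\kappa(A)=\infty$ if $A_d$ is singular.
\end{defi}

Let $e_j$ be the $j$-th block column of the identity. One has
\begin{equation}\label{eq:comp}
(z-C_A)^{-1}e_1A_d^{-1}=(z^{d-1},\dots,z,1)^t\otimes P_A(z)^{-1}.
\end{equation}
Taking residues shows that $\mu_0(A,\lambda)\le\kappa(A)$ for every simple eigenvalue, real or not. The main consequence of our results is the following.

\begin{thm}[Every real PEVP is nearly well conditioned]\label{thm:pevp}
There is an absolute constant $C$ with the following property. For all $n,d\ge1$, all $0<\delta\le1/2$ and every $A\in M(n,\R)^{d+1}$ with $\|A\|\le1$, there is $B\in M(n,\R)^{d+1}$ with $nd$ simple eigenvalues such that
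\[
\|B-A\|\le\delta\qquad\text{and}\qquad\kappa(B)\le(d/\delta)^C .
\]
\end{thm}

Corollary \ref{cor:herm} is an analogue for Hermitian coefficients. Theorem \ref{thm:realeig} gives a much sharper bound for real eigenvalues, in both matrix spaces treated explicitly in \cite{BK}.

\begin{remark}
For a single complex matrix, Davidson, Herrero and Salinas \cite{DHS} asked in 1989 whether a perturbation of norm $\delta$ can make $\kappa_V$ bounded in terms of $\delta$ alone; see \cite[Section 5]{BKMS}. Banks, Kulkarni, Mukherjee and Srivastava \cite{BKMS} obtained $4n^{3/2}(1+1/\delta)$, proving a conjecture of Davies \cite{Davies}. Their argument does not apply to real perturbations of real matrices. That case was treated by Banks, Garza-Vargas, Kulkarni and Srivastava \cite{BGKS1} and by Jain, Sah and Sawhney \cite{JSS}; the latter obtained $O(n^2\delta^{-1}\sqrt{\log(n/\delta)})$. These three papers use random perturbations; see \cite{Col} for a deterministic construction. All of these bounds grow with $n$.
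\end{remark}

Section \ref{sec:main} contains the statements of the main results and Section \ref{sec:prelim} the tools. The proofs are in Section \ref{sec:proofs}. In Section \ref{sec:appl} we pass from matrices to matrix polynomials, and two auxiliary lemmas are proved in the Appendix.

\section{Main results}\label{sec:main}

Throughout, $C$ and $c$ denote positive absolute constants, whose values may change from line to line. Theorem \ref{thm:pevp} will follow from the case $\K=\R$ of the next statement.

\begin{thm}\label{thm:matrix}
Let $\K=\R$ or $\C$, let $A\in M(n,\K)$ with $\|A\|\le1$, and let $0<\delta\le1/2$. There is $B\in M(n,\K)$ with simple eigenvalues such that $\|B-A\|\le\delta$ and $\kappa_V(B)\le\delta^{-C}$.
\end{thm}

The proof is designed for $\K=\R$. We carry the easier case $\K=\C$ along because the next theorem uses it.

We find the perturbation by maximizing a penalized logarithmic determinant. Over $\C$, Jensen's formula along complex lines of rank one matrices bounds the resolvent of a maximizer. The space $M(n,\R)$ contains no complex line. However, a real perturbation of rank two can imitate one if its vectors satisfy a bounded number of quadratic equations. These equations can be solved whenever the resolvent has many large singular values. In this way we regularize $A$ up to a defect whose rank does not depend on $n$. The defect is then removed by the known results in bounded dimension.

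A Hermitian pencil leads to a matrix that is self-adjoint for an indefinite inner product. Here there is a further difficulty: its real eigenvalues carry signs, and in general they cannot be moved off the real axis.

\begin{thm}\label{thm:J}
Let $J=J^*=J^{-1}\in M(n,\C)$, let $A$ be Hermitian with $\|A\|\le1$, and let $0<\delta\le1/2$. There is a Hermitian matrix $A'$ such that $\|A'-A\|\le\delta$ and $\kappa_V(JA')\le\delta^{-C}$.
\end{thm}

\begin{cor}\label{cor:herm}
Let $A=(A_0,\dots,A_d)$ be Hermitian matrices with $\|A\|\le1$, and let $0<\delta\le1/2$. There are Hermitian matrices $B=(B_0,\dots,B_d)$ with $\|B-A\|\le\delta$ and $\kappa(B)\le(d/\delta)^{Cd}$.
\end{cor}

For the real eigenvalues, which are the subject of \cite{BK}, the bound can be made explicit and independent of $d$ as well.

\begin{thm}\label{thm:realeig}
Let $V=M(n,\R)$ or $V=Sym(n,\R)$. For every $A\in V^{d+1}$ and $\delta>0$ there is $B\in V^{d+1}$ with simple eigenvalues such that $\|B-A\|\le\delta$ and
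\[
\mu_0(B,\lambda)\le2/\delta\qquad\text{for every eigenvalue }\lambda\in\R\mathrm P^1\text{ of }B.
\]
\end{thm}

The order $1/\delta$ is optimal. Indeed, for $n=d=1$ and $A=0$ one has $\mu_0=(B_0^2+B_1^2)^{-1/2}\ge1/(\sqrt2\delta)$.

\begin{remark}
These are existence theorems, and we give no efficient algorithm for finding $B$. We have not optimized the exponent $C$. For real symmetric coefficients and real symmetric perturbations we control only the real eigenvalues; whether Corollary \ref{cor:herm} holds in that class is left open.
\end{remark}

\section{Preliminaries}\label{sec:prelim}

We write $s_1(M)\ge s_2(M)\ge\cdots$ for the singular values of $M$, continued by zeros. The normalized Ky Fan norm is $\|M\|_{(m)}=\frac1m\sum_{i\le m}s_i(M)$. The following two facts can be found in \cite{Bhatia}.
\begin{itemize}
\item (Weyl) The product of the moduli of any $j$ eigenvalues of $M$ is at most $s_1(M)\cdots s_j(M)$.
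\item (Bhatia--Davis--McIntosh \cite{BDM}) If $N_1,N_2$ are normal and their spectra are at distance $\epsilon>0$, the solution of $N_1X-XN_2=Y$ satisfies $\|X\|\le C\|Y\|/\epsilon$.
\end{itemize}
We also use the dimension-dependent bounds quoted in the introduction, in a weak form.

\begin{thm}[{\cite[Theorem 1.1]{JSS} for $\R$, \cite[Theorem 1.1]{BKMS} for $\C$}]\label{thm:known}
For $M\in M(q,\K)$ and $0<\epsilon<1/2$ there is $E\in M(q,\K)$ with $\|E\|\le\epsilon\|M\|$ and $\kappa_V(M+E)\le(q/\epsilon)^C$.
\end{thm}

\begin{lemma}\label{lem:simple}
If $B\in M(n,\K)$ and $\kappa_V(B)<k$, then $B$ is a limit of matrices $B'\in M(n,\K)$ with simple eigenvalues and $\kappa_V(B')\le k$.
\end{lemma}
\begin{proof}
There is a matrix $H$ with $I\le H\le k^2I$ such that the eigenspaces of $B$ are orthogonal for the form $x^*Hy$. If $B$ is real, conjugation permutes its eigenspaces, so we may replace $H$ by $\re H$. Then $H^{1/2}BH^{-1/2}\in M(n,\K)$ is normal. It is a limit of normal matrices in $M(n,\K)$ with simple eigenvalues.
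\end{proof}

The next lemma shows that a penalty in the Frobenius norm produces a perturbation that is small in the operator norm.

\begin{lemma}\label{lem:max}
Let $V$ be $M(n,\K)$ or the space of Hermitian matrices. Let $A\in V$, let $J$ be unitary, and let $\nu$ be a probability measure with compact support in $\C$. Suppose that
\[
\Phi(B)=\int\log|\det(B-zJ)|\,d\nu(z)-\delta^{-2}\|B-A\|_F^2
\]
is not identically $-\infty$ on $V$. Then $\Phi$ attains its maximum on $V$, and every maximizer satisfies $\|B-A\|\le2\delta$.
\end{lemma}
\begin{proof}
The function $\Phi$ is upper semicontinuous and tends to $-\infty$ at infinity, so it has a maximizer $B$. The matrix $B-zJ$ is invertible for $\nu$-almost every $z$. Let $s=\|B-A\|$, and let $suv^*\in V$ be a leading term of the singular value decomposition of $B-A$.

Replace $B$ by $B-tsuv^*$ with $1/2\le t\le3/2$. This lowers $\|B-A\|_F^2$ by at least $3s^2/4$. It multiplies the determinant by $1-tg$, where $g=sv^*(B-zJ)^{-1}u$. For every $g\in\C$,
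\[
\int_{1/2}^{3/2}\log|1-tg|\,dt\ge-3 .
\]
Indeed, if $|g|\le1/3$ then $|1-tg|\ge1/2$. Otherwise $|1-tg|\ge|t-1/g|/3$, and the integral is at least $-1-\log6$. Averaging over $t$ and using maximality gives $3s^2/(4\delta^2)\le3$.
\end{proof}

\section{Proof of main results}\label{sec:proofs}

In Sections \ref{sec:A} and \ref{sec:B} we assume $\delta\le1/4$, and we call a quantity \emph{polynomially bounded} if it is at most $\delta^{-C}$. It suffices to construct perturbations of norm at most $C\delta$, since $\delta$ can then be replaced by $\delta/C$.

\subsection{Proof of Theorem \ref{thm:matrix}}\label{sec:A}

We begin with the step that overcomes the lack of complex perturbations.

\begin{lemma}\label{lem:few}
Let $A\in M(n,\K)$ and let $\mathcal Z\subset\C$ be a set of $N$ points. There is $B\in M(n,\K)$ with $\|B-A\|\le2\delta$ such that, for each $z\in\mathcal Z$, the matrix $B-z$ has at most $N$ singular values smaller than $\eta=\delta/(6\sqrt N)$.
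\end{lemma}
\begin{proof}
Let $B$ be a maximizer in Lemma \ref{lem:max} for $J=I$ and $\nu$ uniform on $\mathcal Z$. The resolvent $R(z)=(B-z)^{-1}$ exists on $\mathcal Z$. We may assume $n>N$. Fix $z_0\in\mathcal Z$ and put $s=s_{N+1}(R(z_0))$. We must show that $s\le1/\eta$.

There is a subspace $\mathcal U\subset\C^n$ of dimension $N+1$ on which $\|R(z_0)u\|\ge s\|u\|$. Consider the $N$ homogeneous quadratic equations
\[
u^tR(z_0)^tR(z)u=0,\qquad z\in\mathcal Z .
\]
They have a common solution in the complex projective space $\mathrm P(\mathcal U)$, which has dimension $N$. Let $u$ be a unit solution and let $v=R(z_0)u/\|R(z_0)u\|$. Then
\[
v^*R(z_0)u\ge s\qquad\text{and}\qquad\bar v^*R(z)u=0\quad\text{for all }z\in\mathcal Z.
\]
For $\zeta\in\C$ the matrix $X_\zeta=\zeta uv^*+\bar\zeta\,\bar u\bar v^*$ is real. The quotient $\det(B+X_\zeta-z)/\det(B-z)$ is a $2\times2$ determinant with an off-diagonal entry $\bar\zeta\,\bar v^*R(z)u=0$. Hence, for $z\in\mathcal Z$, it equals
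\[
\bigl(1+\zeta\,v^*R(z)u\bigr)\bigl(1+\bar\zeta\,\bar v^*R(z)\bar u\bigr).
\]

Now average over the circle $|\zeta|=r$. By Jensen's formula, the mean of $\log|1+\zeta g|$ is $\max(0,\log(r|g|))$. So the mean increase of $\log|\det|$ is nonnegative at every point of $\mathcal Z$, and it is at least $\log(rs)$ at $z_0$. Since $X_\zeta$ has mean zero and $\|X_\zeta\|_F\le2r$, the mean increase of the penalty is at most $4r^2/\delta^2$. Maximality gives
\[
\frac1N\log(rs)\le\frac{4r^2}{\delta^2}.
\]
The choice $r=e/s$ yields $s\le2e\sqrt N/\delta\le1/\eta$.
\end{proof}

Next we pass from a finite set to a grid. Grids are used in a similar way in \cite{FR} and \cite{BGKS2}. Let
\[
\mathcal I=\{k\in\Z[i]:|\re k|,|\im k|\le3\delta^{-3}\}.
\]
For $h>0$ and $k\in\mathcal I$ let $\square_k$ be the axis-parallel square with centre $hk$ and side $h$. Let $\Gamma_h$ be the union of the boundaries of these squares.

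\begin{lemma}\label{lem:grid}
Let $A\in M(n,\K)$ with $\|A\|\le1$. There are $B\in M(n,\K)$ with $\|B-A\|\le3\delta$, a mesh $h\in[\delta^3,2\delta^3]$ and a polynomially bounded integer $N$ such that $R(z)=(B-z)^{-1}$ satisfies
\[
\|R(z)\|\le\delta^{-C}\qquad\text{and}\qquad s_{N+1}(R(z))\le C\delta^{-5}\qquad\text{for all }z\in\Gamma_h.
\]
\end{lemma}
\begin{proof}
The grid $\Gamma=\Gamma_{\delta^3}$ has length at most $C\delta^{-3}$ and lies in the disc $|z|\le5$. Take $N=\lceil C_0\delta^{-8}\rceil$ with $C_0$ a large absolute constant, and $\eta=\delta/(6\sqrt N)$. Then $c\delta^5\le\eta\le\delta^5$, and there is a set $\mathcal Z\subset\Gamma$ of $N$ points that is $\eta/100$-dense in $\Gamma$. Let $B_0$ be given by Lemma \ref{lem:few}, and let $\Omega$ be the $\eta/2$-neighbourhood of $\mathcal Z$.

\emph{A random perturbation of bounded rank.} Consider the left and right singular vectors of the matrices $B_0-z$, $z\in\mathcal Z$, whose singular values are smaller than $\eta$. They lie in the complex span of the columns of an $n\times q$ matrix $U$ over $\K$ with orthonormal columns $u_a$, where $1\le q\le4N^2$. Put $\Pi=UU^*$ and
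\[
B=B_0+tU\Xi U^*,\qquad t=\eta/(4q),
\]
where the entries of the $q\times q$ matrix $\Xi$ are independent and uniform in $[-1,1]$. Then $\|B-B_0\|\le\eta/4$. For $z\in\Omega$ it follows that:
\begin{itemize}
\item[(a)] $B-z$ has at most $N$ singular values smaller than $\eta/4$;
\item[(b)] $B-z$ and $(B-z)^*$ are bounded below by $\eta/4$ on $\ker\Pi$.
\end{itemize}
By (b), every vector $x$ satisfies $\|x\|\le C\eta^{-1}(\|(B-z)x\|+\|\Pi x\|)$, and the same holds for the adjoint. Therefore
\[
\|R(z)\|\le C\eta^{-1}(1+\|\Pi R(z)\|)\le C\eta^{-2}(1+\|U^*R(z)U\|).
\]

We now use the fractional moment estimate of Aizenman and Molchanov \cite{AM}. For almost every $z$ the matrix $B-z$ is almost surely invertible. As a function of the single entry $\xi=\Xi_{ab}$, the number $u_b^*R(z)u_a$ is either zero or of the form $1/(t\xi+w)$ with $w\in\C$. Hence $\mathbb E\,|u_b^*R(z)u_a|^{1/2}\le2t^{-1/2}$. We can therefore fix $\Xi$ so that
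\begin{equation}\label{eq:frac}
\int_\Omega\|R(z)\|^{1/2}\,d\,\mathrm{Area}(z)\quad\text{is polynomially bounded.}
\end{equation}

\emph{Few eigenvalues lie near the grid.} By \eqref{eq:frac}, each point of $\mathcal Z$ is within $\eta/100$ of a point $z_1$ at which $\|R(z_1)\|$ is polynomially bounded. Suppose that $j\ge N$ eigenvalues of $B$ lie within $\eta/8$ of $z_1$. Weyl's inequality and (a) give
\[
(8/\eta)^j\le\|R(z_1)\|^N(4/\eta)^{j-N},
\]
so $j\le CN\log(1/\delta)$. Hence the number $p$ of eigenvalues within $\eta/20$ of $\Gamma$ is polynomially bounded.

\emph{Choice of the mesh.} Let $h=(1+\omega)\delta^3$ with $0\le\omega\le\eta/500$. Then $\Gamma_h=(1+\omega)\Gamma$ lies within $\eta/100$ of $\Gamma$. As $\omega$ varies, every line of the grid moves with speed at least $\delta^3/2$, and at most one horizontal and one vertical line come close to a given point. So, for $\rho\le\eta/100$, the set of $\omega$ for which $\Gamma_h$ passes within $\rho$ of the spectrum has measure at most $Cp\rho\delta^{-3}$. With $\rho=c\eta\delta^3/(p+1)$ we can choose $\omega$ outside this set.

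For $z\in\Gamma_h$ the disc of radius $\rho$ about $z$ lies in $\Omega$ and contains no eigenvalue. The function $\|R\|^{1/2}$ is subharmonic on this disc, so \eqref{eq:frac} gives the first claim. The second claim is (a).
\end{proof}

The grid cuts the spectrum into clusters of diameter about $h$. Replacing each cluster by its centre need not be a small perturbation, because the spectral subspaces are far from orthogonal. The next lemma shows that the clusters can be collapsed by a perturbation that avoids two prescribed subspaces, provided that these subspaces are spread over many clusters.

\begin{lemma}\label{lem:collapse}
There is an absolute constant $\sigma>0$ with the following property. Let $P_k$, $k\in\mathcal I$, be orthogonal projections with sum $I$, and let $D=\sum_kkP_k$. Let $T$ commute with every $P_k$ and satisfy $\|T\|\le1$. Let $\Lambda,\Lambda'$ be orthogonal projections with $\|\Lambda P_k\|,\|\Lambda'P_k\|\le\sigma$ for all $k$. Then there are matrices $X,Y$ with $\|X\|\le1/2$, $\|Y\|\le2$ and
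\begin{equation}\label{eq:collapse}
D+T-(I-\Lambda)Y(I-\Lambda')=(I+X)D(I+X)^{-1}.
\end{equation}
If $T,\Lambda,\Lambda'$ are real and $\overline{P_k}=P_{\bar k}$ for all $k$, then $X$ and $Y$ can be chosen real.
\end{lemma}
\begin{proof}
For a matrix $Q$ put $[Q]=\max_{j,k}\|P_jQP_k\|$ and
\[
Q^0=\sum_kP_kQP_k,\qquad X(Q)=\sum_{j\ne k}\frac{P_jQP_k}{k-j}.
\]
Then $X(Q)D-DX(Q)=Q-Q^0$ and $\|Q^0\|\le[Q]$. By Lemma \ref{lem:mult} there is an absolute constant $\epsilon\in(0,1]$ such that $\|X(Q)\|\le1/2$ on the compact convex set
\[
\mathcal Q=\{Q:\|Q\|\le7,\ [Q]\le\epsilon\}.
\]
For $Q\in\mathcal Q$ let $X=X(Q)$, $Y=T+Q^0$ and
\[
Y_1=Y-(I-\Lambda)Y(I-\Lambda')=\Lambda Y(I-\Lambda')+Y\Lambda'.
\]
Thus $\|Y\|\le2$ and $\|Y_1\|\le4$. The left side of \eqref{eq:collapse} equals $D+Y_1-Q^0$. Hence \eqref{eq:collapse} is equivalent to $(Y_1-Q^0)(I+X)=Q-Q^0$, that is, to
\[
Q=\Psi(Q):=Y_1(I+X)-Q^0X.
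\]
By Brouwer's theorem it suffices to show that $\Psi(\mathcal Q)\subset\mathcal Q$.

Clearly $\|\Psi(Q)\|\le6+1/2$. To estimate the blocks, note that $XP_k=R_kQP_k$, where $R_k=\sum_{j\ne k}P_j/(k-j)$. Splitting this sum at $|j-k|=L$ gives
\[
\|\Lambda'R_k\|\le(2L+1)^2\sigma+1/L .
\]
Now write $\Psi(Q)=\Lambda Y(I-\Lambda')(I+X)+Y\Lambda'+Y\Lambda'X-Q^0X$ and bound the four terms in turn:
\[
[\Psi(Q)]\le3\sigma+2\sigma+14\bigl((2L+1)^2\sigma+1/L\bigr)+\epsilon/2 .
\]
This is at most $\epsilon$ if we first choose $L$ large and then $\sigma$ small.

Under the reality assumptions, $Q^0$ and $X(Q)$ are real whenever $Q$ is real. We then apply Brouwer's theorem to the real matrices in $\mathcal Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:matrix}]
Let $B,h,N$ be as in Lemma \ref{lem:grid}. Since $\|B\|<2$, the spectrum of $B$ lies in the interiors of the squares. Let $E_k$ be the Riesz projection of $B$ for $\square_k$, and let $T_0=B/h-\sum_kkE_k$. For $p\ge0$,
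\begin{equation}\label{eq:contour}
T_0^pE_k=-\frac1{2\pi i}\oint_{\partial\square_k}(z/h-k)^pR(z)\,dz,\qquad|z/h-k|\le2^{-1/2}.
\end{equation}
If $\K=\R$, then $\overline{E_k}=E_{\bar k}$ and $T_0$ is real. In that case the matrices $S,T,D,\Pi,\Lambda,\Lambda'$ defined below are real too.

\emph{Step 1: an adapted norm.} Following Rota \cite{Rota}, define $S=S^*>0$ by
\[
\|Sx\|^2=\sum_k\sum_{p\ge0}\|T_0^pE_kx\|^2 .
\]
By \eqref{eq:contour} the series converges and $\|S\|$ is polynomially bounded. So is $\|S^{-1}\|$, because $\|x\|\le\sum_k\|E_kx\|\le|\mathcal I|^{1/2}\|Sx\|$. The matrices $P_k=SE_kS^{-1}$ are orthogonal projections, $T=ST_0S^{-1}$ has norm at most one, and
\[
SBS^{-1}=h(D+T),\qquad D=\sum_kkP_k .
\]
On the range of $E_k$ we have $\|x\|\le\|Sx\|$. Hence
\begin{equation}\label{eq:left}
\|S^{-1}P_k\|\le1 .
\end{equation}

The companion bound holds up to bounded rank. On $\Gamma_h$ we have
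\[
\|R(z)\|_{(m)}\le s_{N+1}(R(z))+\frac Nm\|R(z)\|\le C\delta^{-5}
\]
for a suitable polynomially bounded integer $m$. The matrix $P_kS=SE_k$ has the same singular values as the map $x\mapsto(T_0^pE_kx)_{p\ge0}$. By \eqref{eq:contour},
\[
s_m(P_kS)\le\sum_{p\ge0}\|T_0^pE_k\|_{(m)}\le Ch\delta^{-5}\le K,\qquad K:=C\delta^{-2}.
\]
Let $\Pi_k\le P_k$ be the spectral projection of $P_kS^2P_k$ for the eigenvalues larger than $K^2$, and let $\Pi=\sum_k\Pi_k$. Then $\Pi$ has rank at most $m|\mathcal I|$, and
\begin{equation}\label{eq:right}
\|P_k(I-\Pi)S\|\le K .
\end{equation}

\emph{Step 2: collapsing the clusters.} Put $G=S^{-2}$ and $G'=K^{-2}(I-\Pi)S^2(I-\Pi)$. By \eqref{eq:left} and \eqref{eq:right}, $P_kGP_k\le I$ and $P_kG'P_k\le I$. Let $\Lambda$ and $\Lambda'$ be the spectral projections of $G$ and $G'$ for the eigenvalues larger than $\sigma^{-2}$. Since $\Lambda\le\sigma^2G$ and $\Lambda'\le\sigma^2G'$, Lemma \ref{lem:collapse} applies. Let $X,Y$ be the matrices it provides, and put $Z=(I-\Lambda)Y(I-\Lambda')$.

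By the choice of $\Lambda$ and $\Lambda'$,
\[
\|S^{-1}(I-\Lambda)\|\le1/\sigma,\qquad\|(I-\Lambda')(I-\Pi)S\|\le K/\sigma .
\]
Consequently the matrix $B_1=B-hS^{-1}Z(I-\Pi)S\in M(n,\K)$ satisfies
\[
\|B_1-B\|\le2hK/\sigma^2\le C\delta .
\]
Let $W=S^{-1}(I+X)$. Both $\|W\|$ and $\|W^{-1}\|$ are polynomially bounded, and \eqref{eq:collapse} gives
\[
W^{-1}B_1W=hD+F,\qquad F=h(I+X)^{-1}Z\Pi(I+X).
\]
Here $hD$ is normal, $\|hD+F\|\le C$, and $F$ has rank at most $m|\mathcal I|$.

\emph{Step 3: removing the defect.} Let $\mathcal L$ be the sum over $k$ of the spaces $P_k(\operatorname{range}F+\operatorname{range}F^*)$. Its dimension is at most $2m|\mathcal I|^2$, which is polynomially bounded. If $\K=\R$, it is invariant under conjugation. Both $\mathcal L$ and $\mathcal L^\perp$ are invariant under $D$ and $F$. Moreover $F$ vanishes on $\mathcal L^\perp$, so $hD+F$ is normal there.

Apply Theorem \ref{thm:known} to the restriction of $hD+F$ to $\mathcal L$, with $\epsilon=\delta/(\|W\|\,\|W^{-1}\|)$. Conjugating back by $W$, we obtain a matrix in $M(n,\K)$ within $C\delta$ of $B_1$ whose $\kappa_V$ is polynomially bounded. Lemma \ref{lem:simple} makes its eigenvalues simple.
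\end{proof}

\subsection{Proof of Theorem \ref{thm:J}}\label{sec:B}

We split the matrix into a part that can be perturbed freely and a part with real spectrum. Maximality will show that the second part is already well conditioned. This is a quantitative form of Krein's principle that stably real eigenvalues have definite type; see \cite{GLR}.

Let $\nu$ be the arcsine distribution on $[-2,2]$. Its potential is
\[
g(\lambda)=\int\log|x-\lambda|\,d\nu(x)=\log|w|,\qquad\text{where }\lambda=w+1/w,\ |w|\ge1 .
\]
Thus $g\ge0$, $g$ vanishes on $[-2,2]$, and $g(\lambda)\ge|\im\lambda|/4$ when $|\im\lambda|\le1$. Let $A_1$ be a Hermitian maximizer in Lemma \ref{lem:max} for this measure, and let $B=JA_1$. Then $\|A_1-A\|\le2\delta$ and $\|B\|\le3/2$. The integral in $\Phi(A_1)$ is the sum of $g$ over the eigenvalues of $B$.

Let $V_+$ be the spectral subspace of $B$ for the open upper half-plane. The form $x^*Jy$ vanishes on $V_+$, and $(JV_+)^\perp$ is invariant under $B$. Put $V_0=(V_++JV_+)^\perp$. Use the orthogonal decomposition $\C^n=V_+\oplus V_0\oplus JV_+$, and identify $JV_+$ with $V_+$ by means of $J$. Then
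\begin{equation}\label{eq:tri}
J=\begin{pmatrix}0&0&I\\0&J_0&0\\I&0&0\end{pmatrix},\qquad
B=\begin{pmatrix}B_+&*&*\\0&B_0&*\\0&0&B_+^*\end{pmatrix}.
\end{equation}
Here $J_0B_0$ is Hermitian and the spectrum of $B_0$ lies in $[-3/2,3/2]$. If $X$ is Hermitian and $Y$ is arbitrary, then $J\diag(Y,J_0X,Y^*)$ is Hermitian. So $\diag(Y,J_0X,Y^*)$ is an admissible perturbation of $B$.

\begin{lemma}\label{lem:middle}
The number $\kappa_V(B_0)$ is polynomially bounded.
\end{lemma}
\begin{proof}
Compare $\Phi(A_1)$ with the mean of its values at $A_1\pm\diag(0,X,0)$. Since $g$ is nonnegative and vanishes on the spectrum of $B_0$, we obtain, for every Hermitian $X$,
\begin{equation}\label{eq:stable}
\sum_ig\bigl(\lambda_i(B_0+J_0X)\bigr)\le2\delta^{-2}\|X\|_F^2 .
\end{equation}

Let $z=t+iy$ with $|t|\le2$ and $0<y\le1$. Let $x\in V_0$ be a unit vector with $x^*J_0x=0$, and put $w=J_0(B_0-z)x$. Then $x^*w$ is real, so
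\[
X=(x^*w)xx^*-wx^*-xw^*
\]
is Hermitian. It satisfies $Xx=-w$ and $\|X\|_F^2\le2\|w\|^2$. Thus $z$ and $\bar z$ are eigenvalues of $B_0+J_0X$, and \eqref{eq:stable} gives $\|(B_0-z)x\|^2\ge\delta^2y/8$.

Any unit vector $x$ with $|x^*J_0x|<1$ is within $|x^*J_0x|$ of a unit vector on which the form vanishes: rescale its components in the two eigenspaces of $J_0$ to length $2^{-1/2}$. Since $\|B_0-z\|\le4$, all unit vectors satisfy
\begin{equation}\label{eq:neutral}
\|(B_0-z)x\|+4|x^*J_0x|\ge\delta\sqrt{y/8}.
\end{equation}

We draw two conclusions. First, $y|x^*J_0x|=|\im x^*J_0(B_0-z)x|\le\|(B_0-z)x\|$. Together with \eqref{eq:neutral} and the identity $B_0^*=J_0B_0J_0$, this gives
\begin{equation}\label{eq:offaxis}
\|(B_0-t\mp iy)^{-1}\|\le15\,\delta^{-1}y^{-3/2}.
\end{equation}
Second, take $y=\epsilon:=\delta^2/32$ in \eqref{eq:neutral}. For $t\in[-2,2]$ we find that $x^*J_0x\ne0$ on the set
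\[
\mathcal N_t=\{x\in V_0:\|x\|=1,\ \|(B_0-t)x\|<\epsilon\}.
\]

Let $\Sigma\subset(-2,2)$ be the open set of real $t$ for which $\mathcal N_t$ is not empty. For $t\in\Sigma$ the set $\mathcal N_t$ is connected, since it deformation retracts onto the unit sphere of a complex subspace. Hence $x^*J_0x$ has a single sign on $\mathcal N_t$. This sign is locally constant in $t$, so it is constant on each component of $\Sigma$.

Let $(a_j,b_j)$ be the components that meet the spectrum, with signs $\varsigma_j$ and Riesz projections $E_j$. Each has length at least $2\epsilon$, so there are at most $2/\epsilon$ of them. The resolvent has norm at most $1/\epsilon$ at $a_j$ and $b_j$, and hence at most $2/\epsilon$ within distance $\epsilon/2$ of these points. By \eqref{eq:offaxis} it is polynomially bounded on the whole boundary of the rectangle $[a_j,b_j]\times[-1,1]$. Therefore $\Theta=\sum_j\varsigma_jE_j$ has polynomially bounded norm.

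An eigenvector $x$ at the bottom of a nontrivial Jordan chain would satisfy $x^*J_0x=0$, which we have excluded. So $B_0$ is diagonalizable. Its eigenspaces are $J_0$-orthogonal, and $\varsigma_jJ_0$ is positive definite on those belonging to $(a_j,b_j)$. Hence $H=J_0\Theta$ is positive definite, and $B_0$ is self-adjoint for the form $x^*Hy$. Since $\Theta^2=I$, we have $\|H\|=\|H^{-1}\|=\|\Theta\|$. It follows that $\kappa_V(B_0)\le\|\Theta\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:J}]
By Theorem \ref{thm:matrix} with $\K=\C$, there is a matrix within $C\delta$ of $B_+$ with $\kappa_V<k$, where $k$ is polynomially bounded. Put $\epsilon=\delta/k$. Keep the eigenvectors of this matrix, and move each eigenvalue by at most $2\epsilon$ so that its imaginary part lies in $(4\Z+1)\epsilon$. The resulting matrix $B_+'$ satisfies $\|B_+'-B_+\|\le C\delta$ and $\kappa_V(B_+')\le k$.

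Replace $B_+$ and $B_+^*$ in \eqref{eq:tri} by $B_+'$ and $B_+'^*$. This gives a matrix $JA'$ with $A'$ Hermitian and $\|A'-A\|\le C\delta$. By Lemma \ref{lem:middle}, all three diagonal blocks have polynomially bounded $\kappa_V$. Their spectra are at mutual distance at least $\epsilon$. Make the diagonal blocks normal by a block diagonal similarity. Then remove the three off-diagonal blocks by solving three Sylvester equations. By the Bhatia--Davis--McIntosh inequality, all these similarities have polynomially bounded condition numbers.
\end{proof}

\subsection{Proof of Theorem \ref{thm:realeig}}

Here we replace the logarithmic determinant by the nuclear norm $\|\cdot\|_1$, which is convex. Let $f(\theta)\in\R^{d+1}$ be the unit vector in the direction of $(\cos^j\theta\,\sin^{d-j}\theta)_{j=0}^d$. For $B\in V^{d+1}$ put
\[
M_B(\theta)=\sum_jf_j(\theta)B_j,\qquad\varphi(B)=\int_0^\pi\|M_B(\theta)\|_1\,d\theta .
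\]
Suppose that $\theta_0$ corresponds to a simple real eigenvalue, with real unit eigenvectors $r,\ell$. In homogeneous coordinates, \eqref{eq:mu} reads $\mu_0=1/|b|$ with $b=\ell^tM_B'(\theta_0)r$; see \cite{DT,BK}.

Let $\tau=\delta/4$. The function $\varphi$ is convex and has linear growth. So, for each $A$, the function $\varphi(B)-\|B-A\|_F^2/(2\tau)$ has a maximizer $B\in V^{d+1}$. Put $p=(B-A)/\tau$. Maximality says that
\begin{equation}\label{eq:touch}
\varphi(B+X)\le\varphi(B)+\langle p,X\rangle+\|X\|_F^2/(2\tau)\qquad\text{for all }X\in V^{d+1}.
\end{equation}

\emph{Size of the perturbation.} By \eqref{eq:touch}, $p$ is the only subgradient of $\varphi$ at $B$. Let $U(\theta)\in V$ be the partial isometry in the polar decomposition of $M_B(\theta)$. The tuple $(\int_0^\pi f_jU\,d\theta)_j$ is a subgradient, so it equals $p$. Hence $\|B-A\|\le\pi\tau<\delta$.

\emph{Simplicity of the eigenvalues.} We use the contact set argument of Alexandrov, Bakelman and Pucci. Let $B,B'$ be maximizers for $A,A'$, with subgradients $p,p'$. Bound $\varphi(B'+X)$ from below by convexity at $B$, and from above by \eqref{eq:touch} at $B'$. With $X=\tau(p-p')$ this gives
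\[
\varphi(B)+\langle p,B'-B\rangle+\tfrac\tau2\|p-p'\|_F^2\le\varphi(B').
\]
Adding the symmetric inequality yields $\tau\|p-p'\|_F^2\le\langle p-p',B-B'\rangle$. Since $A=B-\tau p$, we get $\|A-A'\|_F\le\|B-B'\|_F$.

Thus $A$ is a Lipschitz function of its maximizer. The tuples that do not have $nd$ simple eigenvalues form an algebraic subset of $V^{d+1}$. It is a proper subset, as diagonal tuples show, so it has measure zero. Its image under a Lipschitz map also has measure zero. After an arbitrarily small change of $A$, we may therefore assume that $B$ has simple eigenvalues.

\emph{The condition numbers.} Let $\theta_0,r,\ell,b$ be as above, with $\ell=r$ in the symmetric case. For small $t>0$ take $X_j=tf_j(\theta_0)\ell r^t$. Then $X\in V^{d+1}$ and $\|X\|_F=t$. The matrix $M=M_B(\theta_0)$ has corank one, so by \cite{Watson}
\[
\|M+Z\|_1=\|M\|_1+\tr(U(\theta_0)^tZ)+|\ell^tZr|+o(\|Z\|).
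\]
At $\theta=\theta_0+s$ with $|s|\le t/|b|$ it follows that
\[
\|M_{B+X}\|_1+\|M_{B-X}\|_1-2\|M_B\|_1=2(t-|bs|)+o(t),
\]
uniformly in $s$. At all other $\theta$ the left side is nonnegative, by convexity. We integrate over a period and apply \eqref{eq:touch} to $X$ and $-X$:
\[
2t^2/|b|+o(t^2)\le\varphi(B+X)+\varphi(B-X)-2\varphi(B)\le t^2/\tau .
\]
Hence $\mu_0=1/|b|\le1/(2\tau)=2/\delta$. \qed

\section{Applications of main results}\label{sec:appl}

We now apply Theorems \ref{thm:matrix} and \ref{thm:J} to the companion matrix, and convert the resulting perturbation into a perturbation of the coefficients. In both proofs we first change $A_d$ by at most $\delta/2$, keeping it real or Hermitian, so that $\|A_d^{-1}\|\le2/\delta$ and $\|A_d\|\le1$. Then $\|C_A\|\le Cd/\delta$.

\begin{proof}[Proof of Theorem \ref{thm:pevp}]
Let $\epsilon=\delta/(2d)^{C_1}$ with $C_1$ a large absolute constant. Applying Theorem \ref{thm:matrix} to a multiple of $C_A$, we find a real matrix $E$ with $\|E\|\le\epsilon$ such that $C_A+E$ has simple eigenvalues and $\kappa_V(C_A+E)\le(d/\delta)^C$.

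Write $N_A=\diag(A_d,I,\dots,I)$ and $L_A(z)=N_A(z-C_A)$. Lemma \ref{lem:pencil}, applied to $\Delta=-N_AE$, gives real $X,Y,B$ with $\|X\|,\|Y\|,\|B-A\|\le\delta/4$ and
\[
(I+Y)N_A(z-C_A-E)(I+X)=L_B(z).
\]
In particular $\|B_d^{-1}\|\le4/\delta$. Comparing coefficients of $z$ gives
\[
C_B=(I+X)^{-1}(C_A+E)(I+X).
\]
So $B$ has simple eigenvalues and $\kappa(B)\le(d/\delta)^C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:herm}]
We use the self-adjoint triples of Gohberg, Lancaster and Rodman \cite{GLR}. Let $H$ be the Hermitian block Hankel matrix with blocks $H_{ij}=A_{2d+1-i-j}$, $1\le i,j\le d$, where $A_k=0$ for $k>d$. Then $HC_A$ is Hermitian. The norms of $H$, $H^{-1}$ and $C_A^j$, $j\le d$, are at most $(d/\delta)^{Cd}$.

Let $\epsilon=(d/\delta)^{-C_1d}$ with $C_1$ large. Apply Theorem \ref{thm:J} with $J=\operatorname{sign}H$ to a multiple of $|H|^{-1/2}HC_A|H|^{-1/2}$. We obtain a matrix $M$ such that
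\[
\|M-C_A\|\le\epsilon,\qquad HM\text{ is Hermitian},\qquad\kappa_V(M)\le(d/\delta)^{Cd}.
\]

The block column $Y_0=e_1A_d^{-1}$ satisfies $Y_0^*HC_A^j=e_{d-j}^t$ for $0\le j<d$. Consider the following system of Hermitian equations for a block column $Y$:
\begin{equation}\label{eq:triple}
Y^*HM^jY=0,\qquad0\le j\le d-2 .
\end{equation}
When $M=C_A$ it has the solution $Y_0$. The derivative there is $\dot Y\mapsto(\dot Y_{d-j}+\dot Y_{d-j}^*)_j$, which has an obvious right inverse. By the contraction principle, \eqref{eq:triple} has a solution with $\|Y-Y_0\|\le(d/\delta)^{C_2d}\epsilon$, where $C_2$ does not depend on $C_1$.

Let $T$ be the matrix with block rows $Y^*HM^{d-1},\dots,Y^*HM,Y^*H$. It is close to $I$, and $TMT^{-1}$ is a block companion matrix. By \eqref{eq:triple}, $TY=e_1Q$ with $Q$ close to $A_d^{-1}$. Define $B$ by $B_d=Q^{-1}$ and $C_B=TMT^{-1}$. If $C_1$ is large enough, then $\|B-A\|\le\delta/4$ and $\kappa(B)\le(d/\delta)^{Cd}$. Finally, \eqref{eq:comp} gives
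\[
P_B(z)^{-1}=e_d^t(z-C_B)^{-1}e_1Q=Y^*H(z-M)^{-1}Y .
\]
The right side is Hermitian for real $z$, so the matrices $B_j$ are Hermitian.
\end{proof}

\section*{Appendix}

The first lemma refines the Fourier method of \cite{BDM}. We use the notation of Lemma \ref{lem:collapse}.

\begin{lemma}\label{lem:mult}
There is an absolute constant $C$ such that $\|X(Q)\|\le\|Q\|/28+C[Q]$ for all $Q$.
\end{lemma}
\begin{proof}
Identify $\Z[i]$ with $\Z^2$, and give the torus $\mathbb T^2$ its normalized measure. The function $\gamma_t(\theta)=\sum_m\bar m\,e^{-t|m|^2}e^{im\cdot\theta}$ is a first derivative of the heat kernel. Its $L^1$ norm is $O(t^{-1/2})$ for $t\le1$ and decays exponentially for $t\ge1$. Hence $\gamma=\int_0^\infty\gamma_t\,dt$ belongs to $L^1(\mathbb T^2)$. Its Fourier coefficients are $1/m$ for $m\ne0$ and $0$ for $m=0$. With the unitary matrices $U_\theta=\sum_ke^{ik\cdot\theta}P_k$ we thus have
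\[
X(Q)=\int\gamma(\theta)\,U_\theta QU_\theta^*\,d\theta .
\]
Fix a trigonometric polynomial $\tilde\gamma$ with $\|\gamma-\tilde\gamma\|_{L^1}\le1/28$. The contribution of $\gamma-\tilde\gamma$ has norm at most $\|Q\|/28$. The contribution of $\tilde\gamma$ is a fixed finite linear combination of the matrices $\sum_jP_jQP_{j+m}$, and each of these has norm at most $[Q]$.
\end{proof}

The second lemma is a result of Van Dooren and Dewilde \cite{VDD}. We need it with constants independent of $n$. The pencil $L_A(z)$ is an affine function of $A$. Its first block row is $(zA_d+A_{d-1},A_{d-2},\dots,A_0)$. The remaining rows form a pencil $K(z)$ with blocks $-I$ in position $(i,i)$ and $zI$ in position $(i,i+1)$, for $1\le i<d$.

\begin{lemma}\label{lem:pencil}
There is an absolute constant $C$ such that the following holds with $\vartheta=(2d)^C$. If $A$ and $\Delta$ are real, $\|A\|\le1$ and $\|\Delta\|\le\vartheta^{-3}$, then there are real $X,Y,B$ with
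\[
(I+Y)(L_A(z)+\Delta)(I+X)=L_B(z),\qquad\|X\|,\|Y\|,\|B-A\|\le\vartheta\|\Delta\|.
\]
\end{lemma}
\begin{proof}
The linear part of the equation is given by the map
\[
(X,Y,\dot A)\mapsto YL_A+L_AX-(L_{A+\dot A}-L_A).
\]
The remaining terms are $\Delta$ and $YL_AX+Y\Delta+\Delta X+Y\Delta X$. By the contraction principle, it suffices to show that this map has a right inverse of norm $(2d)^{O(1)}$ on the space of all real pencils.

Take the first block column of $Y$ to be zero. Let $Y''$ be the rest of its first block row, and let $Y'$ be the remaining $(d-1)\times(d-1)$ block matrix. The last $d-1$ block rows of the linear equation prescribe the blocks
\[
X_{ij}+Y'_{ij}\quad\text{and}\quad X_{i+1,j}+Y'_{i,j-1},\qquad1\le i<d,\ 1\le j\le d,
\]
where $Y'_{i0}=Y'_{id}=0$. The unknowns with a given value of $j-i$ form a chain $X_{ij},Y'_{ij},X_{i+1,j+1},\dots$. The equations prescribe the sums of neighbours in each chain. They also prescribe the last term if $j>i$, and the first term if $j<i$. So they can be solved by substitution, and each unknown is a signed sum of at most $2d$ given blocks.

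In the first block row, choose $Y''$ so that $Y''K(z)$ matches the coefficients of $z$ in columns $2,\dots,d$. What remains is matched by $\dot A$.
\end{proof}

\end{document}
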